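\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,amscd}
\newtheorem{remark}{Remark}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\coh}{\operatorname{coh}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\Kos}{\operatorname{Kos}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\ad}{\operatorname{ad}}

\begin{document}
\title[$K$-theory of enveloping algebras]{Algebraic $K$-theory of enveloping algebras of infinite dimensional Lie algebras}
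\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal enveloping algebra of an arbitrary Lie algebra over a field has the same algebraic $K$-theory as the field. In particular, its finitely generated projective modules are stably free. The result holds for all flat Lie algebras over regular Noetherian rings, including all torsion-free Lie rings, and at every central charge. It extends Quillen's theorem for finite dimensional Lie algebras and gives the Lie algebra analogue of the $K$-theoretic Farrell--Jones conjecture for torsion-free groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a Lie algebra over a commutative ring $k$ and let $U(L)$ be its universal enveloping algebra.

A basic problem about $U(L)$ is to describe its finitely generated projective modules and its invertible matrices up to stabilization, and more generally to compute the groups $K_n(U(L))$. For a torsion-free group $G$ the corresponding problem is the subject of the Farrell--Jones conjecture \cite{LR}. That conjecture predicts, among other things, that finitely generated projective $\Z G$-modules are stably free and that the Whitehead group and the negative $K$-groups vanish. For Lie algebras the question is whether $K_n(k)\to K_n(U(L))$ is an isomorphism.

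Quillen proved this for finite dimensional Lie algebras over a field, as an application of his theorem on filtered rings (\cite{Q}, \S 6, Theorem 7; see \cite{LZ} for an equivariant version). The locally finite dimensional case follows by taking direct limits. Free Lie algebras are covered by a theorem of Gersten \cite{G}, and further examples come from the results on amalgamated products in \cite{W} and \cite{BL}. As far as we know the general case has remained open, even for $K_0$ and even for the Witt algebra and the affine Kac--Moody algebras.

Quillen's theorem concerns a filtered ring $A$ such that $\gr A$ is Noetherian and $F_0A$ has finite flat dimension over $\gr A$. For the standard filtration of $U(L)$ both conditions fail as soon as $L$ is infinite dimensional. His proof works in the abelian categories of finitely generated modules over $A$ and over its Rees ring, and these are no longer available. The enveloping algebra of the Witt algebra is not Noetherian \cite{SW}. For an affine Kac--Moody algebra neither the enveloping algebra nor its Rees ring is even coherent \cite{ST}. Moreover, in these examples $U(L)$ has infinite global dimension.

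In this paper we solve the problem with no finiteness assumption on $L$. We also allow a central charge. If $\omega:\Lambda^2L\to k$ is a $2$-cocycle, let $\widehat L=L\oplus kc$ be the corresponding central extension and put
$$U_\omega(L)=U(\widehat L)/(c-1).$$
Thus $U_0(L)=U(L)$. The quotients of the enveloping algebras of affine and Virasoro algebras at a fixed central charge have this form. A left Noetherian ring is called \emph{regular} if all its finitely generated left modules have finite projective dimension.

\begin{theorem}\label{thm-main}
Let $k$ be a commutative regular Noetherian ring, $L$ a Lie algebra over $k$ which is flat as a $k$-module, and $\omega$ a $2$-cocycle on $L$. Then the natural map
$$K_n(k)\longrightarrow K_n(U_\omega(L))$$
is an isomorphism for every $n\in\Z$.
\end{theorem}

The theorem applies to every Lie algebra over a field of any characteristic and to every torsion-free Lie ring. In these cases finitely generated projective modules are stably free and $K_1(U_\omega(L))=k^\times$. It follows that every Lie algebra of type $FP$ over a field is of type $FL$. We obtain similar results for smash products, for connected Hopf algebras and for a class of Lie superalgebras. Neither flatness nor regularity can be omitted (Remark \ref{rem-sharp}).

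We keep Quillen's plan of comparing $A$ with its Rees ring $R$ and with $R/tR=\gr A$. The point is that coherence is needed only for modules killed by a power of $t$. These are controlled by $\gr A$, and a polynomial ring over a field is coherent in any number of variables. For $K_0$ over a field this gives an elementary proof (Proposition \ref{prop-K0}). For the higher groups we use the localization theorem for perfect complexes and the d\'evissage theorem of Burklund and Levy \cite{BL}. Over a general base ring even $\gr A$ may fail to be coherent, and we handle this by treating one prime ideal of $k$ at a time.

\section{Preliminaries}

Rings are unital, modules are left modules, and gradings are by $\Z$. Maps of graded modules preserve degrees, and $M(j)_i=M_{i+j}$.

For a graded ring $T$ let $D(T)$ be the derived $\infty$-category of \emph{graded} $T$-modules. Its compact objects form the thick subcategory $\Perf(T)$ generated by the modules $T(j)$. A graded module is \emph{perfect} if it lies in $\Perf(T)$, that is, if it has a finite resolution by finitely generated graded projective modules. Direct summands of perfect modules are perfect. If two terms of a short exact sequence are perfect, so is the third.

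A graded ring $S$ is \emph{regular coherent} if every finitely presented graded $S$-module is perfect. No uniform bound on the lengths of the resolutions is required. Such a ring is graded coherent, so the category $\coh S$ of finitely presented graded modules is closed under kernels, cokernels and extensions. Hence $\Perf(S)$ consists of the complexes with bounded, finitely presented cohomology. The standard $t$-structure restricts to a bounded $t$-structure on $\Perf(S)$ with heart $\coh S$.

\begin{lemma}\label{lem-union}
Let $S$ be a directed union of graded subrings $S_\alpha$ which are left Noetherian and regular. If $S$ is a flat right $S_\alpha$-module for all $\alpha$, then $S$ is regular coherent.

In particular, let $B$ be a regular left Noetherian ring placed in degree $0$, and let $X$ be any set of central variables of positive degrees. Then $B[X]$ is regular coherent.
\end{lemma}

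\begin{proof}
A finite presentation of a graded module $M$ has its entries in some $S_\alpha$. Thus $M=S\otimes_{S_\alpha}M_\alpha$ for a finitely generated graded $S_\alpha$-module $M_\alpha$. This module is perfect, and flatness shows that $M$ is perfect. For the last assertion take the subrings $B[X']$ with $X'\subset X$ finite. They qualify because polynomial and Laurent polynomial rings in finitely many variables over $B$ are left Noetherian and regular (\cite{Bas}, Chapter XII, \S 2).
\end{proof}

We write $K_n$, $n\in\Z$, for the nonconnective $K$-groups of a ring or of a small idempotent complete stable $\infty$-category. The $K$-groups of a ring are those of its category of perfect complexes. The functors $K_n$ commute with filtered colimits and satisfy the additivity theorem; see \cite{BGT} for these foundations. We use four further results.

\begin{itemize}
\item[(K1)] \emph{Localization} (\cite{TT}; \cite{N}, Theorem 2.1; \cite{Sch}; \cite{BGT}). Let $\cD$ be a compactly generated stable $\infty$-category, and let $\cE$ be the localizing subcategory generated by a set of compact objects of $\cD$. Then the category $\cE^c$ of compact objects of $\cE$ is the thick subcategory generated by this set, and there is a natural long exact sequence
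$$\cdots\to K_n(\cE^c)\to K_n(\cD^c)\to K_n((\cD/\cE)^c)\to K_{n-1}(\cE^c)\to\cdots\qquad(n\in\Z).$$

\item[(K2)] \emph{Graded projective modules} (\cite{Q}, \S 3). Let $T=\bigoplus_{i\geq0}T_i$. Every finitely generated graded projective $T$-module is a finite sum of modules $T(-j)\otimes_{T_0}P$ with $P$ finitely generated projective over $T_0$. For $n\geq0$ the functor $T\otimes_{T_0}-$ induces an isomorphism
$$K_n(T_0)\otimes\Z[q,q^{-1}]\simeq K_n(\Perf(T)),$$
where $q$ acts by $M\mapsto M(-1)$.

\item[(K3)] \emph{D\'evissage} (\cite{BL}, Theorem 1.3). Let $\Phi:\cC\to\cD$ be an exact functor of small idempotent complete stable $\infty$-categories, and let $\cC$ have a bounded $t$-structure. Suppose that the image of $\Phi$ generates $\cD$ as a thick subcategory and that $\Phi$ is fully faithful on the heart of $\cC$. Then
\begin{equation}\label{eq-dev}
K_n(\Phi)\text{ is an isomorphism for all }n\geq0,\qquad K_{-1}(\cC)=K_{-1}(\cD)=0.
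\end{equation}

\item[(K4)] \emph{Negative groups} (\cite{Bas}, Chapter XII, \S 7). For a ring $B$ and $m\geq1$, the group $K_{-m}(B)$ is a direct summand of $K_0(B[z_1^{\pm1},\ldots,z_m^{\pm1}])$, naturally in $B$.
\end{itemize}

The result (K3) builds on Quillen's d\'evissage theorem, Barwick's theorem of the heart \cite{Bar} and the vanishing theorem of Antieau, Gepner and Heller \cite{AGH}. We say that an exact functor $\Phi:\cC\to\cD$ has the \emph{d\'evissage property} if it satisfies \eqref{eq-dev}, whether or not $\cC$ has a $t$-structure.

\section{Rees rings}

By a \emph{filtered ring} we mean a ring $A$ with additive subgroups $F_0A\subset F_1A\subset\cdots$ such that $1\in F_0A$, $F_iA\cdot F_jA\subset F_{i+j}A$ and $A=\bigcup_iF_iA$. We put
$$A_0=F_0A,\qquad R=\bigoplus_{i\geq0}(F_iA)\,t^i\subset A[t],\qquad S=R/tR=\gr A.$$
The element $t$ is a central nonzero divisor of degree $1$. We have $R_0=S_0=A_0$ and $R[t^{-1}]=A[t,t^{-1}]$. Taking the degree zero part identifies graded $A[t,t^{-1}]$-modules with $A$-modules. The resulting exact functor $M\mapsto M[t^{-1}]_0$ sends $R(-j)\otimes_{A_0}P$ to $A\otimes_{A_0}P$.

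For a finitely generated projective $A_0$-module $P$ there is a natural exact sequence
\begin{equation}\label{eq-t}
0\to R(-1)\otimes_{A_0}P\xrightarrow{\ t\ }R\otimes_{A_0}P\to S\otimes_{A_0}P\to0.
\end{equation}
In particular $S$ is perfect over $R$. Hence every perfect complex over $S$ is perfect over $R$.

\subsection{Modules killed by a power of $t$}

Suppose that $S$ is regular coherent. For $a\geq1$ let $\cN_a$ be the class of graded $R$-modules which have a filtration with at most $a$ factors, all in $\coh S$. These modules are perfect over $R$. The following lemma is standard; compare \cite{BL}, \S 2.

\begin{lemma}\label{lem-N}
Let $f:M\to N$ be a map of graded $R$-modules with $M\in\cN_a$ and $N\in\cN_b$. Then $\ker f\in\cN_a$, while $\coker f$ and the image of $f$ lie in $\cN_b$.
\end{lemma}

\begin{proof}
The image is the kernel of $N\to\coker f$, so it is enough to treat kernels and cokernels. We use induction on $a+b$. The case $a=b=1$ is the coherence of $S$.

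Let $a>1$. Choose $M'\subset M$ with $M'\in\cN_1$ and $M/M'\in\cN_{a-1}$. Let $f'$ be the restriction of $f$ to $M'$ and let $g:M/M'\to\coker f'$ be the induced map. The induction hypothesis applies first to $f'$ and then to $g$. The claim follows from $\coker f\simeq\coker g$ and the exact sequence
$$0\to\ker f'\to\ker f\to\ker g\to0.$$

Let $b>1$. Choose $N'\subset N$ with $N'\in\cN_1$ and $N/N'\in\cN_{b-1}$. Let $f'':M\to N/N'$ and $h:\ker f''\to N'$ be induced by $f$. The induction hypothesis applies first to $f''$ and then to $h$. Now use $\ker f=\ker h$ and the exact sequence
$$0\to\coker h\to\coker f\to\coker f''\to0.\qedhere$$
\end{proof}

\subsection{Projective modules}

The next proposition is also a consequence of Theorem \ref{thm-filtered} below. We give a direct proof, which needs no higher $K$-theory.

\begin{proposition}\label{prop-K0}
Suppose that $S$ is regular coherent, and let $P$ be a finitely generated projective $A$-module. Then there are finitely generated projective $A_0$-modules $P'$ and $P''$ such that
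$$P\oplus(A\otimes_{A_0}P')\simeq A\otimes_{A_0}P''.$$
\end{proposition}

\begin{proof}
Write $P=A^re$ and $Q=A^r(1-e)$, where $e$ is an idempotent matrix acting on row vectors. Choose $m\geq1$ so that the entries of $e$ lie in $F_mA$. Then $et^m$ is a matrix over $R$, homogeneous of degree $m$. Inside $A[t,t^{-1}]^r$ consider the graded $R$-modules
$$\widetilde P=R^r\cap P[t,t^{-1}],\qquad \widetilde Q=R^r\cap Q[t,t^{-1}].$$
For $v\in R^r$ we have
$$v\,et^m\in t^mR^r\iff ve\in R^r\iff v\in\widetilde P\oplus\widetilde Q.$$
Therefore $R^r/(\widetilde P\oplus\widetilde Q)$ is isomorphic to the image of the map
$$(R/t^mR)^r\longrightarrow (R/t^mR)^r(m),\qquad v\mapsto v\,et^m.$$
The source and the target lie in $\cN_m$, as one sees by filtering by powers of $t$. By Lemma \ref{lem-N} so does the image, which is therefore perfect. It follows that $\widetilde P\oplus\widetilde Q$ is perfect, and hence so is $\widetilde P$.

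Take a finite resolution of $\widetilde P$ by finitely generated graded projective modules and apply $M\mapsto M[t^{-1}]_0$. By the first assertion of (K2) we obtain an exact sequence
$$0\to A\otimes_{A_0}P_d\to\cdots\to A\otimes_{A_0}P_0\to P\to0$$
with all $P_i$ finitely generated projective over $A_0$. It splits since $P$ is projective. Take for $P'$ the sum of the $P_i$ with $i$ odd, and for $P''$ the sum of those with $i$ even.
\end{proof}

By Lemma \ref{lem-union} and the Poincar\'e--Birkhoff--Witt theorem, this already shows that finitely generated projective $U(L)$-modules are stably free when $k$ is a field.

\begin{remark}\label{rem-noncoh}
\normalfont
Proposition \ref{prop-K0} does not cover all torsion-free Lie rings. If the additive group of $L$ is $\Q^2$, then
$$S=\Sym_\Z(L)=\Z+(x,y)\Q[x,y].$$
The ideal $Sx\cap Sy=xy\,\Q[x,y]$ is not finitely generated, since its lowest homogeneous component is $\Q xy$. Thus $S$ is not coherent.
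\end{remark}

\subsection{Complexes with support}

Let $T$ be any graded ring and let $\bx=(x_1,\ldots,x_d)$ be a finite, possibly empty, sequence of central homogeneous elements. Let $D_\bx(T)$ consist of those $M\in D(T)$ for which $M[x_i^{-1}]=0$ for all $i$, and put
$$\Perf_\bx(T)=\Perf(T)\cap D_\bx(T).$$
These categories depend only on the radical of the ideal generated by $\bx$ in the center of $T$. We write $\Kos(\bx;M)$ for the Koszul complex, obtained from $M$ by taking successively the cones of multiplication by $x_1,\ldots,x_d$.

We need the following graded form of a familiar argument from \cite{TT} and \cite{N}.

\begin{proposition}\label{prop-support}
\begin{itemize}
\item[(i)] The thick subcategory $\Perf_\bx(T)$ is generated by the complexes $\Kos(\bx;T)(j)$, $j\in\Z$.
\item[(ii)] Let $\Sigma$ be a multiplicative set of central homogeneous elements of $T$. Then the functors
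$$\bigcup_{f\in\Sigma}\Perf_{\bx,f}(T)\longrightarrow\Perf_\bx(T)\longrightarrow\Perf_\bx(\Sigma^{-1}T)$$
induce a long exact sequence of $K$-groups in all degrees.
\end{itemize}
\end{proposition}

\begin{proof}
If $M\in D_\bx(T)$ and the cone of $x_i$ on $M$ is zero, then $M\simeq M[x_i^{-1}]=0$. By induction,
\begin{equation}\label{eq-detect}
M\in D_\bx(T)\ \text{ and }\ \Kos(\bx;M)=0\quad\Longrightarrow\quad M=0.
\end{equation}
The Koszul complex is self-dual up to a shift and a twist. So $R\Hom(\Kos(\bx;T)(j),M)$ vanishes for all $j$ exactly when $\Kos(\bx;M)=0$. By \eqref{eq-detect} the complexes $\Kos(\bx;T)(j)$ are compact generators of $D_\bx(T)$. Their thick closure is therefore $D_\bx(T)^c$, and it is contained in $\Perf_\bx(T)$. Conversely, objects of $\Perf_\bx(T)$ are compact in $D_\bx(T)$, since this subcategory is closed under direct sums. This proves (i) and shows that $D_\bx(T)^c=\Perf_\bx(T)$.

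The localization functor $D_\bx(T)\to D_\bx(\Sigma^{-1}T)$ has a fully faithful right adjoint, namely restriction of scalars. Hence it identifies its target with $D_\bx(T)/\cE$, where $\cE$ is its kernel. The compact objects $\Kos(\bx,f;T)(j)$, $f\in\Sigma$, lie in $\cE$. Suppose that $M\in\cE$ is right orthogonal to all of them. Then every $f\in\Sigma$ acts invertibly on $\Kos(\bx;M)$, so
$$\Kos(\bx;M)\simeq\Kos(\bx;\Sigma^{-1}M)=0.$$
By \eqref{eq-detect}, $M=0$. Thus these objects generate $\cE$.

The union in (ii) is directed, because $\Perf_{\bx,f}(T)\subset\Perf_{\bx,fg}(T)$. By (i) it is the thick closure of the generators of $\cE$. Now (K1) gives (ii).
\end{proof}

\section{$K$-theory of filtered rings}

We keep the notation $A$, $A_0$, $R$, $S$ of the previous section. By a filtered $k$-algebra we mean a filtered ring with a homomorphism $k\to A_0$ whose image is central in $A$. For a prime ideal $\p\subset k$ let $\kappa(\p)$ be the residue field of $k_\p$. Theorem \ref{thm-main} will be deduced from the following statement.

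\begin{theorem}\label{thm-filtered}
Let $A$ be a filtered ring and $S=\gr A$. Suppose that one of the following conditions holds.
\begin{itemize}
\item[(a)] The graded ring $S$ is regular coherent.
\item[(b)] The ring $A$ is a filtered algebra over a commutative regular Noetherian ring $k$, the $k$-module $S$ is flat, and $S\otimes_k\kappa(\p)$ is regular coherent for every prime ideal $\p\subset k$.
\end{itemize}
Then $K_n(A_0)\to K_n(A)$ is an isomorphism for all $n\geq0$.
\end{theorem}

Restriction of scalars along $R\to S$ defines an exact functor
$$\rho:\Perf(S)\longrightarrow\Perf_t(R).$$
The first lemma reduces the theorem to a statement about $\rho$. The calculation in it is Quillen's (\cite{Q}, \S 6), carried out for perfect complexes instead of finitely generated modules.

\begin{lemma}\label{lem-reduction}
If $\rho$ has the d\'evissage property, then $K_n(A_0)\to K_n(A)$ is an isomorphism for all $n\geq0$.
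\end{lemma}

\begin{proof}
Apply Proposition \ref{prop-support}(ii) to $T=R$, with $\bx$ empty and $\Sigma$ the set of powers of $t$. The category $\Perf(R[t^{-1}])$ is equivalent to the category of perfect complexes over $A$. Using the d\'evissage property we get a long exact sequence
$$\cdots\to K_n(\Perf(S))\xrightarrow{\ \alpha_n\ }K_n(\Perf(R))\to K_n(A)\to K_{n-1}(\Perf(S))\to\cdots.$$
Since $K_{-1}(\Perf_t(R))=0$, it ends with $K_0(\Perf(R))\to K_0(A)\to0$.

By (K2), for $n\geq0$ the source and the target of $\alpha_n$ are both $K_n(A_0)\otimes\Z[q,q^{-1}]$. The map $\alpha_n$ commutes with $q$. The additivity theorem applied to \eqref{eq-t} shows that it is multiplication by $1-q$. Hence $\alpha_n$ is injective, and $K_n(A_0)\otimes1$ maps isomorphically onto its cokernel. By exactness this cokernel is $K_n(A)$. The resulting isomorphism is induced by
$$P\mapsto(R\otimes_{A_0}P)[t^{-1}]_0=A\otimes_{A_0}P,$$
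so it is the natural map.
\end{proof}

A sequence $\bx$ of central elements of $T$ is called regular if each $x_i$ acts injectively on $T/(x_1,\ldots,x_{i-1})$. In the next lemma no coherence is assumed of $T$.

\begin{lemma}\label{lem-regular}
Let $\bx$ be a regular sequence of central homogeneous elements in a graded ring $T$, and suppose that $\overline T=T/(\bx)$ is regular coherent. Then restriction of scalars $\Perf(\overline T)\to\Perf_\bx(T)$ has the d\'evissage property.
\end{lemma}

\begin{proof}
The complex $\Kos(\bx;T)$ is a resolution of $\overline T$. So the functor is well defined, and its image generates $\Perf_\bx(T)$ by Proposition \ref{prop-support}(i). The category $\Perf(\overline T)$ has a bounded $t$-structure with heart $\coh\overline T$. Let $M$ and $N$ lie in this heart. Negative Ext groups between modules vanish, so the mapping spaces from $M$ to $N$ in $D(\overline T)$ and in $D(T)$ are the discrete sets $\Hom_{\overline T}(M,N)$ and $\Hom_T(M,N)$. These sets coincide, since $T\to\overline T$ is surjective. Thus (K3) applies.
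\end{proof}

Under condition (b) we cannot apply Lemma \ref{lem-regular} to $R\to S$, because $S$ need not be coherent (Remark \ref{rem-noncoh}). We use it instead to compare both the source and the target of $\rho$ with the fibers of $S$.

\begin{lemma}\label{lem-flat}
Under condition {\rm(b)} of Theorem \ref{thm-filtered}, the functor $\rho$ has the d\'evissage property.
\end{lemma}

\begin{proof}
For an ideal $I\subset k$ write $\Perf_I$ for $\Perf_\bx$, where $\bx$ is any finite sequence of generators of $I$. Consider the restriction functors
$$\rho_I:\Perf_I(S)\longrightarrow\Perf_{I,t}(R).$$
We show that all of them have the d\'evissage property. The case $I=0$ is the lemma.

Suppose not. As $k$ is Noetherian, we may choose $I$ maximal among the ideals for which the property fails. Then $I\neq k$, since for $I=k$ both categories are zero. Let $\p$ be a prime minimal over $I$, and put $\Sigma=k\setminus\p$. Restriction of scalars commutes with localization at $\Sigma$, so we have a commutative diagram
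$$
\begin{CD}
\bigcup_{f\in\Sigma}\Perf_{I+(f)}(S) @>>> \Perf_I(S) @>>> \Perf_I(S_\p)\\
@V{\rho'}VV @V{\rho_I}VV @V{\rho''}VV\\
\bigcup_{f\in\Sigma}\Perf_{I+(f),t}(R) @>>> \Perf_{I,t}(R) @>>> \Perf_{I,t}(R_\p).
\end{CD}
$$
By Proposition \ref{prop-support}(ii) it induces a map of long exact sequences of $K$-groups.

For $f\in\Sigma$ the ideal $I+(f)$ is strictly larger than $I$, so $\rho_{I+(f)}$ has the d\'evissage property. Since $K$-groups commute with filtered colimits, so does $\rho'$.

Next consider $\rho''$. The local ring $k_\p$ is regular, so its maximal ideal is generated by a regular sequence $\by$. By the minimality of $\p$ this maximal ideal is the radical of $Ik_\p$. We may therefore replace $I$ by $\by$ in the right column. The sequence $\by$ is regular on $S_\p$, because $S_\p$ is flat over $k_\p$. The element $t$ is a nonzero divisor in $R_\p$ with quotient $S_\p$. Hence $(t,\by)$ is a regular sequence in $R_\p$, and
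$$R_\p/(t,\by)=S_\p/(\by)=S\otimes_k\kappa(\p).$$
This ring is regular coherent by assumption. Consider the restriction functors
$$\Perf(S\otimes_k\kappa(\p))\longrightarrow\Perf_\by(S_\p)\xrightarrow{\ \rho''\ }\Perf_{t,\by}(R_\p).$$
By Lemma \ref{lem-regular}, the first functor and the composite have the d\'evissage property. Hence $\rho''$ has it too.

In each row of the diagram $K_{-1}$ vanishes on the two outer categories, and so it vanishes on the middle one. The maps $K_n(\rho')$ and $K_n(\rho'')$ are isomorphisms for all $n\geq-1$. By the five lemma, $K_n(\rho_I)$ is an isomorphism for all $n\geq0$. This contradicts the choice of $I$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm-filtered} and \ref{thm-main}}

The functor $\rho$ has the d\'evissage property in both cases of Theorem \ref{thm-filtered}. In case (a) this is Lemma \ref{lem-regular} with $T=R$ and $\bx=(t)$. In case (b) it is Lemma \ref{lem-flat}. Lemma \ref{lem-reduction} now gives Theorem \ref{thm-filtered}.

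Let $k$, $L$ and $\omega$ be as in Theorem \ref{thm-main}, and give $A=U_\omega(L)$ its standard filtration. A flat module is a filtered colimit of finitely generated free modules, and the Poincar\'e--Birkhoff--Witt theorem holds for Lie algebras with such an underlying module \cite{H}. Thus
$$\gr U(\widehat L)=\Sym_k(L)[c].$$
The symbol of $c-1$ is the nonzero divisor $c$. Hence the associated graded ideal of $(c-1)$ is $(c)$, and we get $A_0=k$ and $S=\Sym_k(L)$. This algebra is a filtered colimit of polynomial algebras, so it is flat over $k$. Its fibers
$$S\otimes_k\kappa(\p)=\Sym_{\kappa(\p)}(L\otimes_k\kappa(\p))$$
are polynomial rings over fields, and they are regular coherent by Lemma \ref{lem-union}. Condition (b) holds, and Theorem \ref{thm-main} follows for $n\geq0$.

For $m\geq1$ put $k'=k[z_1^{\pm1},\ldots,z_m^{\pm1}]$. This ring is regular Noetherian, $L\otimes_kk'$ is flat over it, and
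$$A[z_1^{\pm1},\ldots,z_m^{\pm1}]=U_\omega(L\otimes_kk').$$
By the case already proved, $K_0(k')\to K_0(A[z_1^{\pm1},\ldots,z_m^{\pm1}])$ is an isomorphism. By (K4) the map $K_{-m}(k)\to K_{-m}(A)$ is a retract of it, and so is an isomorphism as well. This completes the proof of Theorem \ref{thm-main}. \qed

\subsection{Applications}

\begin{corollary}\label{cor-low}
Let $L$ be a Lie algebra over a field $k$, or a torsion-free Lie ring with $k=\Z$, and let $A=U_\omega(L)$.
\begin{itemize}
\item[(i)] Every finitely generated projective $A$-module is stably free.
\item[(ii)] After stabilization, every invertible matrix over $A$ is a product of elementary matrices and a matrix $\operatorname{diag}(u,1,\ldots,1)$ with $u\in k^\times$.
\item[(iii)] We have $K_n(A)=0$ for $n<0$, and $K_n(A[z_1,\ldots,z_m])\simeq K_n(A)$ for all $n$ and $m$.
\end{itemize}
\end{corollary}

\begin{proof}
We have $K_0(k)=\Z$, $K_1(k)=k^\times$ and $K_n(k)=0$ for $n<0$, so everything except the last assertion is immediate from Theorem \ref{thm-main}. For that assertion apply the theorem over $k[z_1,\ldots,z_m]$ and use the homotopy invariance of $K$-theory for regular Noetherian rings.
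\end{proof}

A Lie algebra $L$ over a field $k$ is of type $FP$ (respectively $FL$) if the trivial module has a finite resolution by finitely generated projective (respectively free) $U(L)$-modules. For such $L$ and a finite dimensional module $V$ put $\chi(L,V)=\sum_i(-1)^i\dim H_i(L,V)$. The last assertion below is the Lie algebra version of a theorem of Rosset \cite{R}, and we use his localization argument.

\begin{corollary}\label{cor-FL}
Let $L$ be a Lie algebra of type $FP$ over a field $k$. Then $L$ is of type $FL$, and $\chi(L,V)=\chi(L,k)\dim V$ for every finite dimensional module $V$. If $L$ has a nonzero abelian ideal, then $\chi(L,k)=0$.
\end{corollary}

\begin{proof}
By Corollary \ref{cor-low}(i) the trivial module has a finite resolution by finitely generated stably free modules. Adding contractible complexes of finitely generated free modules makes all its terms free. If their ranks are $r_i$, then $\chi(L,V)=\sum_i(-1)^ir_i\dim V$. This gives the first two assertions.

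Let $N\neq0$ be an abelian ideal, and put $B=U(N)$ and $\Sigma=B\setminus\{0\}$. Filter $U(L)$ by $F_i=B\,U_i(L)$, where $U_i(L)$ is the standard filtration. The associated graded ring is the commutative ring $B\otimes\Sym(L/N)$. For $s\in\Sigma$ we have $(\ad s)^{i+1}F_i=0$, and hence
$$s^{i+1}F_i\subset F_is,\qquad F_is^{i+1}\subset sF_i.$$
So $\Sigma$ is an Ore set, and $A=\Sigma^{-1}U(L)$ is filtered by the subgroups $\Sigma^{-1}F_i$. Its associated graded ring is a polynomial ring over the field $\Sigma^{-1}B$. By Theorem \ref{thm-filtered}(a), the class $[A]$ has infinite order in $K_0(A)$.

Now $A$ is flat over $U(L)$, and $A\otimes_{U(L)}k=0$ because $N$ annihilates $k$. The free resolution therefore becomes an exact complex over $A$. Hence $\sum_i(-1)^ir_i[A]=0$ in $K_0(A)$, and $\chi(L,k)=0$.
\end{proof}

\begin{corollary}\label{cor-other}
The map $K_n(B)\to K_n(A)$ is an isomorphism for all $n\in\Z$ in each of the following cases.
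\begin{itemize}
\item[(i)] The ring $B$ is a regular left Noetherian algebra over a field, a Lie algebra $L$ over this field acts on $B$ by derivations, and $A=B\#U(L)$.
\item[(ii)] The ring $B$ is a field of characteristic zero, and $A$ is a Hopf algebra over $B$ which is connected, that is, has one-dimensional coradical.
\item[(iii)] The ring $B$ is a field of characteristic zero with algebraic closure $\overline B$, and $A=U(L)$ for a Lie superalgebra $L=L_{\bar0}\oplus L_{\bar1}$ over $B$ such that $[x,x]\neq0$ for all nonzero $x\in L_{\bar1}\otimes\overline B$.
\end{itemize}
\end{corollary}

\begin{proof}
In each case we give a filtration with $A_0=B$ such that $\gr A$ satisfies the hypotheses of Lemma \ref{lem-union}. These hypotheses are preserved when finitely many central Laurent variables of degree $0$ are adjoined. Theorem \ref{thm-filtered}(a) and (K4) then give the result.

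In case (i) the filtration by the subspaces $B\,U_i(L)$ has $\gr A=B\otimes\Sym(L)$.

In case (ii) take the coradical filtration. The connected graded Hopf algebra $\gr A$ is commutative (\cite{Sw}, Theorem 11.2.5). In characteristic zero it is therefore a polynomial algebra on homogeneous generators, by Leray's theorem (\cite{MM}, Theorem 7.5).

In case (iii) give $L_{\bar1}$ degree $1$ and $L_{\bar0}$ degree $2$. Then $\gr A=U(L')$, where $L'$ has the same underlying space and the same bracket of odd elements as $L$, but its even part is central. The superalgebra $L'$ is the directed union of its finite dimensional subalgebras $\mathfrak a=W\oplus V$, where $V\subset L_{\bar1}$ and $[V,V]\subset W\subset L_{\bar0}$. Each $U(\mathfrak a)$ is connected graded and Noetherian, and $U(L')$ is free over it.

It remains to see that $U(\mathfrak a)$ is regular. The Chevalley--Eilenberg complex $\Sym(V^*)\otimes\Lambda(W^*)$, which computes $\Ext^*_{U(\mathfrak a)}(B,B)$, is the Koszul complex of the components of the quadratic map $x\mapsto[x,x]$. Its cohomology is finitely generated over the quotient of $\Sym(V^*)$ by these quadrics. This quotient is finite dimensional by the assumption and the Nullstellensatz. Hence $\Ext^*_{U(\mathfrak a)}(B,B)$ is finite dimensional, and $U(\mathfrak a)$ has finite global dimension.
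\end{proof}

\begin{remark}\label{rem-sharp}
\normalfont
Both hypotheses of Theorem \ref{thm-main} are needed. For the abelian Lie ring $L=\Z/4\Z$ we have $U(L)=\Z[x]/(4x)$, and $1+2x$ is a unit different from $\pm1$. For $k=\Q[\varepsilon]/(\varepsilon^2)$ and $L=kx$ we have $U(L)=k[x]$, and $1+\varepsilon x$ is a unit which is not in $k$. In both cases the determinant shows that $K_1(k)\to K_1(U(L))$ is not surjective.

These examples disappear in Weibel's homotopy $K$-theory $KH$. We do not know whether $KH_n(B)\to KH_n(B\#U(L))$ is an isomorphism for every algebra $B$ over a field and every Lie algebra $L$ acting on it by derivations.
\end{remark}

\begin{thebibliography}{BGT}

\bibitem[AGH]{AGH} B. Antieau, D. Gepner, J. Heller, \emph{$K$-theoretic obstructions to bounded $t$-structures}, Invent. Math. 216 (2019), 241--300.

\bibitem[Bar]{Bar} C. Barwick, \emph{On exact $\infty$-categories and the Theorem of the Heart}, Compos. Math. 151 (2015), 2160--2186.

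\bibitem[Bas]{Bas} H. Bass, \emph{Algebraic $K$-theory}, Benjamin, New York, 1968.

\bibitem[BGT]{BGT} A. Blumberg, D. Gepner, G. Tabuada, \emph{A universal characterization of higher algebraic $K$-theory}, Geom. Topol. 17 (2013), 733--838.

\bibitem[BL]{BL} R. Burklund, I. Levy, \emph{On the $K$-theory of regular coconnective rings}, Selecta Math. (N.S.) 29 (2023); arXiv:2112.14723.

\bibitem[G]{G} S. M. Gersten, \emph{$K$-theory of free rings}, Comm. Algebra 1 (1974), 39--64.

\bibitem[H]{H} P. J. Higgins, \emph{Baer invariants and the Birkhoff--Witt theorem}, J. Algebra 11 (1969), 469--482.

\bibitem[LZ]{LZ} G. I. Lehrer, R. B. Zhang, \emph{Quantum group actions on rings and equivariant $K$-theory}, arXiv:0912.3569.

\bibitem[LR]{LR} W. L\"uck, H. Reich, \emph{The Baum--Connes and the Farrell--Jones conjectures in $K$- and $L$-theory}, Handbook of $K$-theory, Springer, Berlin, 2005, 703--842.

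\bibitem[MM]{MM} J. Milnor, J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965), 211--264.

\bibitem[N]{N} A. Neeman, \emph{The connection between the $K$-theory localization theorem of Thomason, Trobaugh and Yao and the smashing subcategories of Bousfield and Ravenel}, Ann. Sci. \'Ecole Norm. Sup. 25 (1992), 547--566.

\bibitem[Q]{Q} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, Berlin, 1973, 85--147.

\bibitem[R]{R} S. Rosset, \emph{A vanishing theorem for Euler characteristics}, Math. Z. 185 (1984), 211--215.

\bibitem[Sch]{Sch} M. Schlichting, \emph{Negative $K$-theory of derived categories}, Math. Z. 253 (2006), 97--134.

\bibitem[ST]{ST} S. J. Sierra, J. Timmins, \emph{On coherence of enveloping algebras of infinite-dimensional Lie algebras}, arXiv:2611.27824.

\bibitem[SW]{SW} S. J. Sierra, C. Walton, \emph{The universal enveloping algebra of the Witt algebra is not noetherian}, Adv. Math. 262 (2014), 239--260.

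\bibitem[Swe]{Sw} M. E. Sweedler, \emph{Hopf algebras}, Benjamin, New York, 1969.

\bibitem[TT]{TT} R. W. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Progr. Math. 88, Birkh\"auser, Boston, 1990, 247--435.

\bibitem[W]{W} F. Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. 108 (1978), 135--256.

\end{thebibliography}

\end{document}
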